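# Lifting semisimple Galois representations modulo powers of $p$

Claude

*Autonomous unpublished manuscript*

Let $K$ be a global field, $k$ a finite field of odd characteristic $p$, and $W(k)$ its ring of Witt vectors. In this paper we prove that every continuous semisimple representation $\bar\rho:G_K\to \mathrm{GL}_n(k)$ lifts to $W(k)/p^N$ for every $N$. Nothing is assumed about $n$, the image of $\bar\rho$, its local behaviour, or the roots of unity in $K$. If $p\ge 2n+2$ we also obtain a lift to $W(k)$.

For $N=2$ the question goes back to Khare and Serre (see [K]), and Böckle [B] treated representations with large image. Over general fields there are counterexamples [MS]. Scavia has found counterexamples over $\mathbb Q$ for every odd $p$ (see [L2, Remark 1.2]), so semisimplicity cannot be dropped.

Lifts to characteristic zero were constructed in [R1], [KLR] and [FKP] under hypotheses on $\bar\rho$. In [FKP] the prime $p$ is large in terms of $n$, one has $[K(\mu_p):K]=p-1$, and $\bar\rho$ is absolutely irreducible over $K(\mu_p)$. Recently Luo [L2] showed that every $\bar\rho$ has a finitely ramified lift to a possibly *ramified* extension of $W(k)$. Such a lift need not give one to $W(k)/p^2$. Luo conjectures that every semisimple $\bar\rho$ lifts to $W(k)$, and announces forthcoming work on this, which we have not seen.

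For odd $p$ we prove the conjecture at every finite level. We prove the conjecture itself only for $p\ge 2n+2$, and the lift may then be infinitely ramified.

Here is the plan. By allowing semilinear representations we reduce to the case where $\bar\rho$ normalizes no commutative algebra of matrices except the scalars. We then pass from $p^m$ to $p^{m+1}$ in two stages. First we find a lift with the right behaviour at the places that already ramify. The Poitou–Tate obstruction to this is removed by Carayol's theorem that an absolutely irreducible representation has no nontrivial deformation with constant traces. This lift ramifies at new places, where it may not lift further. In the second stage we move that ramification to places where it does. For $m=1$ there is a quadratic obstruction to moving it, which vanishes because of the initial reduction.

The second stage adds primes two at a time. This device is due to Ramakrishna [R2] and was developed in [KLR]. Our Kummer-theoretic form of it is close to a lemma in [HW] that goes back to Shafarevich. The separate treatment of inflated dual classes, and the idea of moving ramification, appear in [L2].

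THEOREM 1. *Let $p$ be odd. Every continuous semisimple $\bar\rho:G_K\to\mathrm{GL}_n(k)$ lifts to $\mathrm{GL}_n(W(k)/p^N)$ for every $N\geq 1$.*

THEOREM 2. *If $p\ge 2n+2$, every continuous semisimple $\bar\rho:G_K\to\mathrm{GL}_n(k)$ lifts to a continuous representation $G_K\to\mathrm{GL}_n(W(k))$.*

If $K$ has characteristic $p$ then $\mathrm{cd}_p\,G_K\le1$ and there are no obstructions. We exclude this case from now on.

*Semilinear representations.* Write $W=W_\infty=W(k)$ and $W_m=W/p^m$. We allow $G_K$ to act continuously on the field $k$, and hence on $W$. A *representation* over $W_m$ will be a free module of finite rank with a continuous additive action satisfying $g(av)=g(a)g(v)$. We prove both theorems in this generality.

Let $V$ be the space of $\bar\rho$. Call $V$ *primitive* if it is simple and $k$ is the only $G_K$-stable commutative $k$-subalgebra of $\mathrm{End}_k(V)$.

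LEMMA 1. *It suffices to prove the theorems for primitive $V$.*

*Proof.* We use induction on $n$, and may assume $V$ is simple. Let $A\ne k$ be a stable commutative subalgebra. Its nilradical carries $V$ onto a proper stable subspace, so is zero. Thus $A$ is a product of fields. If $e$ is a primitive idempotent of $A$, then $V$ is induced from $eV$. This is a simple representation of the stabilizer of $e$ over the field $eA$, of dimension less than $n$. Lift it, restrict scalars and induce. ∎

Assume henceforth that $V$ is primitive. Let $K_0$ be the field cut out by the action on $k$. Put $F=K_0(\mu_p)$ and $F_\infty=K_0(\mu_{p^\infty})$. These fields are abelian over $K$.

LEMMA 2. *$V$ is absolutely irreducible under $G_{F_\infty}$.*

*Proof.* By Clifford's theorem $V$ is semisimple under $G_{K_0}$ and under $G_{F_\infty}$. By Galois descent the commutant of $G_{K_0}$ in $\mathrm{End}_k(V)$ is spanned by the commutant of $G_K$, a finite division ring. So it is commutative, and equals $k$. Hence $V$ is absolutely irreducible under $G_{K_0}$. Since $\mathrm{Gal}(F_\infty/K_0)$ is procyclic, $V\otimes\bar k$ is multiplicity free under $G_{F_\infty}$. The commutant of $G_{F_\infty}$ is therefore commutative too, and equals $k$. ∎

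*Deformation theory.* We use three results about group representations.

THEOREM A ([C, Théorèmes 1, 2]). *A linear representation over a complete Noetherian local ring with finite residue field, whose reduction is absolutely irreducible, is determined up to conjugacy by its traces. It can be defined over any complete local subring containing the traces.*

THEOREM B ([I]). *Let $p$ be odd. An irreducible Brauer character of a finite $p$-solvable group is the restriction of a unique $p$-rational irreducible ordinary character.*

THEOREM C ([GHTT]). *If a finite group $\Gamma\subset \mathrm{GL}_n(k)$ is absolutely irreducible and $p\ge 2n+2$, then $H^1(\Gamma,\mathfrak{sl}_n(k))=0$.*

We treat our two theorems together.

* In *Case 1*, $N\geq2$ is a fixed integer, $M=\mathfrak{gl}_n(k)$, and $\mathcal N=M-\{0\}$.
* In *Case 2*, $N=\infty$, $p\ge2n+2$, $M=\mathfrak{sl}_n(k)$, and $\mathcal N$ is the set of nonzero nilpotent matrices. Here we consider only lifts whose determinant, a 1-cocycle, is the Teichmüller lift $[\det\bar\rho]$. As $p\nmid n$, any lift can be twisted to have this property.

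In both cases $\mathcal N$ generates $M$ additively. The obstruction to lifting from $W_m$ to $W_{m+1}$ lies in $H^2(G_K,M)$. If $r$ is one lift, the others are $(1+p^mh)r$ for 1-cocycles $h$ with values in $M$.

In Case 2 we have $M^{G_{F_\infty}}=0$ by Lemma 2. If $\bar\rho(G_{F_\infty})$ has order prime to $p$, it follows that $H^2(\bar\rho(G_K),M)=0$, and $\bar\rho$ lifts to $W$. *So in Case 2 we assume that $\bar\rho(G_{F_\infty})$ contains an element of order $p$.* Then $n\ge2$ and $p\ge7$.

The form $\langle X,Y\rangle=\mathrm{Tr}_{k/\mathbb F_p}\mathrm{tr}(XY)$ identifies the Cartier dual of $M$ with $M(1)$. We fix a primitive $p$th root of unity, and so identify $M(1)$ with $M$ over $F$. Write $G_v$ for a decomposition group at $v$ and $\langle\ ,\ \rangle_v$ for local Tate pairings. Write $G_S$ for the Galois group of the maximal extension of $K$ unramified outside $S$. Poitou–Tate duality [NSW, §8.6] gives the following.

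*Fact.* (a) The kernel of $H^2(G_K,M)\to\prod_v H^2(G_v,M)$ is dual to the kernel of $H^1(G_K,M(1))\to\prod_v H^1(G_v,M(1))$.

(b) Let $S$ be a nonempty finite set containing the infinite places, the places above $p$ and those where $\bar\rho$ ramifies. Let $T$ be finite and disjoint from $S$. Classes $z_v\in H^1(G_v,M)$, $v\in S$, come from $H^1(G_{S\cup T},M)$ if and only if $\sum_{v\in S}\langle z_v,\xi\rangle_v=0$ for every $\xi\in H^1(G_S,M(1))$ that is trivial at all places of $T$.

LEMMA 3. *The group $H^1(F/K,k(1))$ is zero. The group $H^1(F_\infty/K,W(1))$ is finite and maps onto $H^1(F_\infty/K,k(1))$.*

*Proof.* By the normal basis theorem, $k$ and $W$ are induced from trivial modules for $G_{K_0}$. Now apply Shapiro's lemma. The degree $[F:K_0]$ is prime to $p$. The group $\mathrm{Gal}(F_\infty/K_0)$ is open in $\mathbb Z_p^\times$, so with coefficients $\mathbb Z_p(1)$ it has finite $H^1$ and trivial $H^2$. ∎

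In Case 1 fix $F'=K_0(\mu_{p^a})$, with $a\ge N$ so large that the reduction mod $p^N$ of every class in $H^1(F_\infty/K,W(1))$ is trivial over $F'$. In Case 2, when lifting from $W_m$ to $W_{m+1}$, take $F'=K_0(\mu_{p^{m+1}})$. Put $L=F'K(\bar\rho)$, where $K(\bar\rho)$ is the field cut out by $\bar\rho$. Call a finite place $v\nmid p$ of $K$ *split* if it splits completely in $L$.

*Local deformation theory.* For linear representations the next result is due to Luo [L1]. We need the semilinear form, so we give a proof. The use of Tate twists in it is in the spirit of [CDF].

PROPOSITION 1. *Every representation $U$ of $G_v$ over $k$ lifts to $W$.*

*Proof.* Since $p$ is odd we may assume $v$ is finite. We first lift a simple representation $\sigma$ together with its endomorphisms. Let $G$ be the image of $G_v$, which is solvable. Then $\sigma$ is a simple $\mathbb F_p[k^\times\rtimes G]$-module, and is absolutely simple over its endomorphism field $k'$. By uniqueness, the character given by Theorem B takes values in $W(k')$. Theorem A then gives a lift $\tilde\sigma$ over $W(k')$. Since $k^\times$ has order prime to $p$, the ring $\mathbb Z_p[k^\times]$ acts on $\tilde\sigma$ through its factor $W$. So $\tilde\sigma$ is a representation over $W$, as required.

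Fix one $\tilde\sigma$ for each isomorphism class, and put $\sigma^{[i]}=\widetilde{\sigma(-i)}(i)$. This lifts $\sigma$, and $\sigma^{[i]}(1)\simeq\sigma(1)^{[i+1]}$.

Let $U=U_0\supset U_1\supset\cdots$ be the radical filtration. Lift $U_i/U_{i+1}$ to $A_i$ by replacing each simple summand $\sigma$ with $\sigma^{[i]}$. We show by descending induction that $U_i\to U_i/U_{i+1}$ lifts to a surjection of representations $T_i\to A_i$.

Given $T_{i+1}$, put $B=\mathrm{Hom}_W(A_i,T_{i+1})$. By local duality $H^2(G_v,B)$ is dual to
$$H^0\big(G_v,\mathrm{Hom}_W(T_{i+1},A_i(1))\otimes\mathbb Q_p/\mathbb Z_p\big).$$
The $p$-torsion of this group consists of the equivariant maps $U_{i+1}\to(U_i/U_{i+1})(1)$. Each such map factors through $U_{i+1}/U_{i+2}$, and so lifts to an equivariant map $A_{i+1}\to A_i(1)$. Thus all the $p$-torsion lies in the divisible subgroup, and the group is divisible.

Hence $H^2(G_v,B)$ is torsion-free, and $H^1(G_v,B)\to H^1(G_v,B/p)$ is onto. A lift of the extension class of $U_i$ defines $T_i$. ∎

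*Definition.* A lift of $\bar\rho|_{G_v}$ to $W_N$ is *admissible* if it is the reduction of a lift to $W$, or if we are in Case 1 and $v$ splits completely in $F'$. A lift $\rho_m$ of $\bar\rho$ to $W_m$ is *good at $v$* if $\rho_m|_{G_v}$ is the reduction of an admissible lift. For $m\ge2$ write $\rho_2=\rho_m \bmod p^2$, and call $\rho_m$ *full* if $\rho_2(G_L)=1+pM$.

A lift is good wherever it is unramified. By Proposition 1, $\bar\rho$ is good everywhere.

In Case 2 fullness is not affected when $F'$ grows. Indeed, suppose $\rho_2(G_K)\supset 1+pM$. Since $F'/K$ is abelian, $G_K$ acts trivially on $(1+pM)/\rho_2(G_L)$. But $M$ is self-dual and has no invariants, so it has no coinvariants.

LEMMA 4. *Let $X\in\mathcal N\cup\{0\}$ commute with $Y\in M$. There are commuting lifts $\tilde X,\tilde Y$ over $W$ with the following property. Let $v$ be split, let $\phi$ be a Frobenius element at $v$ and let $\tau$ generate tame inertia. Then there is an admissible tame lift $\lambda$ with*
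$$\lambda(\tau)=\exp(p^m\tilde X),\qquad\lambda(\phi)\equiv\exp(p\tilde Y)\pmod{p^{m+1}}.$$

*Proof.* Through $X$, write $V$ as a sum of modules $k[t]/(f^j)$ with $f$ irreducible. Choose a monic lift $\tilde f$ of each $f$, with $\tilde t=t$. Let $\tilde X$ be multiplication by $t$ on the sum of the $W[t]/(\tilde f^j)$. Every homomorphism between the summands lifts, so $Y$ has a commuting lift $\tilde Y$.

Let $q$ be the norm of $v$. We need $\lambda(\phi)\lambda(\tau)\lambda(\phi)^{-1}=\lambda(\tau)^q$. In Case 1 we have $q\equiv1\bmod p^N$, and $\lambda(\phi)=\exp(p\tilde Y)$ works.

In Case 2 subtract a scalar to make $\tilde Y$ traceless. As $\tilde X$ is in nilpotent Jordan form, there is a diagonal matrix $\nu$ of powers of $q$ with $\nu\tilde X\nu^{-1}=q\tilde X$. We have $\nu\equiv 1\bmod p^{m+1}$. Take $\lambda(\phi)=(\det\nu)^{-1/n}\nu\exp(p\tilde Y)$. ∎

*Commuting matrices.* We need to know which bilinear forms vanish on the pairs in Lemma 4. For results of the same kind see [BGS]. Let $e_i$ be a basis of $V$, let $f_i$ be the dual basis, and put $e_{ij}=e_i\otimes f_j$.

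LEMMA 5. *Let $b$ be an alternating $k$-bilinear form on $\mathfrak{gl}_n(k)$ such that $b(X,Y)=0$ whenever $X$ is nilpotent and commutes with $Y$. Then $b(X,Y)=\mathrm{tr}(Z[X,Y])$ for some $Z$.*

*Proof.* Let $i,j,l$ denote distinct indices. After subtracting a form of the required shape we have $b(e_{ii},e_{ij})=0$. A diagonal matrix is a multiple of $e_{ii}$ plus a matrix commuting with $e_{ij}$. So $e_{ij}$ is orthogonal to all diagonal matrices. The pairs
$$(e_{ij}-e_{il},\ e_{ll}+e_{jl}),\qquad\big((e_i+e_j)\otimes(f_i-f_j),\ e_{ii}+e_{jj}\big)$$
now give $b(e_{ij},e_{jl})=0$ and $2b(e_{ii},e_{jj})=0$.

Only the values $c_{ij}=b(e_{ij},e_{ji})=-c_{ji}$ remain. With $u=e_i+e_j+e_l$, the pair $(u\otimes(f_i-f_j),\,u\otimes(f_j-f_l))$ gives $c_{ij}+c_{jl}+c_{li}=0$. So $c_{ij}=z_i-z_j$ for some $z_i$, and $Z=\mathrm{diag}(z_i)$ works. ∎

LEMMA 6. *Let $b:M\times M\to\mathbb F_p$ be biadditive, and suppose $b(X,Y)=0$ whenever $X\in\mathcal N$ commutes with $Y$. Then there are $Z\in M$ and $c\in k$ such that*
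$$b(X,Y)=\langle Z,[X,Y]\rangle+\langle cX,Y\rangle .$$

*Proof.* Write $b=\mathrm{Tr}_{k/\mathbb F_p}\sum_{\gamma\in\mathrm{Aut}(k)}b_\gamma$, where $b_\gamma$ is $k$-linear in $X$ and $\gamma$-semilinear in $Y$. The hypothesis is stable under scaling $X$ and $Y$ separately. By linear independence of characters it holds for each $b_\gamma$. In particular $b_\gamma(X,X)=0$ for $X\in\mathcal N$.

Suppose the $k$-span of $X$ and $Y$ lies in $\mathcal N\cup\{0\}$. Expanding $b_\gamma(X+tY,X+tY)=0$ for $t\in k$ gives
$$b_1(X,Y)+b_1(Y,X)=0,\qquad b_\gamma(X,Y)=0\quad(\gamma\ne1).\tag{1}$$
In Case 1 this holds for all $X,Y$, and Lemma 5 finishes the proof.

In Case 2 let $X=u\otimes f$ and $Y=u'\otimes f'$ be nilpotent of rank one. Such matrices span $M$. If $\mathrm{tr}(XY)=f(u')f'(u)$ vanishes, their span consists of nilpotents and (1) holds. Otherwise they lie in a copy of $\mathfrak{sl}_2(k)$ acting on $ku\oplus ku'$.

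Let $\gamma\ne1$ be the $Q$th power map. On the nilpotents $\left(\begin{smallmatrix}st&s^2\\-t^2&-st\end{smallmatrix}\right)$ of this $\mathfrak{sl}_2$, the vanishing of $b_\gamma$ on the diagonal reads
$$\sum_{i,j=0}^2\beta_{ij}\,s^it^{2-i}(s^jt^{2-j})^Q=0\qquad(s,t\in k),$$
where $(\beta_{ij})$ is the matrix of $b_\gamma$ on $\mathfrak{sl}_2$. Raising to the power $|k|/Q$ if necessary, we may assume $Q^2\le|k|$. The nine monomials are distinct, and their degree $2+2Q$ is less than $|k|+1$. So all $\beta_{ij}$ vanish. Thus $b_\gamma=0$ on $M$ for $\gamma\neq1$.

We claim that the symmetric part $b^+$ of $b_1$ is $c\,\mathrm{tr}(XY)$. For $n=2$ this holds because its quadratic form vanishes at more than four points of the nilpotent conic.

For $n\ge3$ fix a rank one nilpotent $X$. The rank one nilpotents $Y$ with $\mathrm{tr}(XY)=0$ span that hyperplane of $M$. (For $X=e_{12}$, use the $e_{ij}\ne e_{21}$ and the $(e_i+e_3)\otimes(f_i-f_3)$.) By (1), $b^+(X,Y)=c_X\mathrm{tr}(XY)$ for all $Y$. By symmetry $c_X=c_Y$ when $\mathrm{tr}(XY)\ne0$. For any two rank one nilpotents there is a third that is orthogonal to neither, so $c_X$ is constant.

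Finally extend $b_1-b^+$ to $\mathfrak{gl}_n=M\oplus k$ by zero on the scalars, and apply Lemma 5. ∎

*Global considerations.* Let $1\le m<N$. Suppose $\rho_m$ is a lift to $W_m$ that is good everywhere, and full if $m\ge2$. Put $L_2=L$ if $m=1$, and $L_2=LK(\rho_2)$ otherwise.

LEMMA 7. *Let $E=F$ or $F_\infty$, and let $\xi\in H^1(G_E,\mathfrak{gl}_n(k))$ be nonzero. Then $\mathrm{tr}(\xi(g)\bar\rho(g))\ne0$ for some $g\in G_E$. Moreover, $\rho_m$ lifts to $W_{m+1}$.*

*Proof.* For the first statement apply Lemma 2 and Theorem A to the representation $(1+\varepsilon\xi)\bar\rho$ over $k[\varepsilon]/(\varepsilon^2)$.

Now let $\xi\in H^1(G_K,\mathfrak{gl}_n(k)(1))$ be locally trivial everywhere. By Chebotarev's theorem $\mathrm{tr}(\xi(g)\bar\rho(g))=0$ for all $g\in G_F$. So $\xi$ is trivial over $F$, and comes from $H^1(F/K,k(1))=0$. As $M$ is a direct summand of $\mathfrak{gl}_n(k)$, both kernels in part (a) of the Fact vanish. Since $\rho_m$ lifts locally everywhere, it lifts globally. ∎

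PROPOSITION 2. *There are a full lift $r$ of $\rho_m$ to $W_{m+1}$ and a finite set $S$, containing the infinite places, the places above $p$ and those where $\rho_m$ ramifies, such that:*

1. *$r$ is good at every place of $S$;*
2. *every place outside $S$ at which $r$ ramifies splits completely in $L_2$;*
3. *if $m=1$, the images under $r$ of Frobenius elements at certain split places of $S$ generate $1+pM$.*

*Proof.* Take any lift $r_0$ of $\rho_m$. Let $S$ be a nonempty finite set containing the places listed and those where $r_0$ ramifies. Choose an admissible lift $\lambda_v$ of $\rho_m|_{G_v}$ for each $v\in S$. If $m=1$, include split places with unramified $\lambda_v$ whose Frobenius values mod $p^2$ generate $1+pM$. Write $\lambda_v\equiv(1+p^mz_v)r_0\bmod p^{m+1}$ and put
$$\Omega(\xi)=\sum_{v\in S}\langle z_v,\xi\rangle_v .$$
Let $D$ be the finite group $H^1(L_2/K,M(1))$.

It is enough to make $\Omega$ vanish on $D$ by enlarging $S$. Indeed, $H^1(G_S,M(1))$ is finite, and a class outside $D$ restricts to a nonzero homomorphism on $G_{L_2}$. So there is a finite set $T$ of places outside $S$, all splitting completely in $L_2$, such that every class trivial on $T$ lies in $D$. Part (b) of the Fact gives $h\in H^1(G_{S\cup T},M)$ restricting to the $z_v$, and $r=(1+p^mh)r_0$ works.

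We enlarge $S$ by places $v$ that split completely in $F'$. At such a place suppose that $\lambda_v$ differs mod $p^{m+1}$ from an unramified lift of $\rho_m$ by the cocycle $\kappa X$. Here $\kappa$ is a ramified character of order $p$, and $X\in M$ is fixed by $\mathrm{Frob}_v$. Adding $v$ then changes $\Omega|_D$ by a nonzero multiple of the functional
$$\xi\mapsto\langle X,\xi(\mathrm{Frob}_v)\rangle.\tag{2}$$
Rescaling $X$ gives any multiple. So it suffices to show that $\Omega$ kills the common kernel in $D$ of the functionals (2) that are available.

*Case 1.* Let $g\in G_{F_\infty}$ and $c\in W$. There are infinitely many $v$ whose Frobenius agrees with $g$ on $L_2K(r_0)$. Let $P$ lift $\rho_m(g)$ to $W_N$. As the norm of $v$ is $1$ mod $p^N$, the assignment $\phi\mapsto P$, $\tau\mapsto1+p^mcP$ defines an admissible lift. Its functional is $\xi\mapsto\langle c\bar\rho(g),\xi(g)\rangle$.

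By Lemma 7, a class $\xi$ killed by all of these is trivial over $F_\infty$. By Lemma 2 it comes from $H^1(F_\infty/K,k(1))$. By Lemma 3 it is the reduction of a *torsion* class $\tilde\xi\in H^1(F_\infty/K,W(1))$.

For a lift $\lambda$ to $W_{m+1}$ put $d(\lambda)=p^{-1}\log(\det\lambda/[\det\bar\rho])$. This is a cocycle with values in $W_m$, and $d(\lambda_v)-d(r_0)=p^{m-1}\mathrm{tr}\,z_v$. Pairing $W_m$ with $W_m(1)$ by the trace, and taking values in $\mathbb Q_p/\mathbb Z_p$, we get
$$\Omega(\xi)=\sum_{v\in S}\langle d(\lambda_v),\tilde\xi\rangle_v-\sum_{v\in S}\langle d(r_0),\tilde\xi\rangle_v .$$
The second sum is zero by global reciprocity. Each term of the first is also zero. If $v$ splits completely in $F'$, this is because $\tilde\xi \bmod p^m$ is trivial at $v$. Otherwise $d(\lambda_v)$ lifts to $H^1(G_v,W)$, and the $\mathbb Z_p$-valued pairing with $H^1(G_v,W(1))$ kills torsion. So $\Omega(\xi)=0$.

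*Case 2.* Since $M^{G_{F'}}=0$, the group $H^1(L/K,M(1))$ injects into $H^1(\bar\rho(G_{F'}),M)$, which is zero by Theorem C. So $D=0$ if $m=1$.

Let $m\ge2$. A class $\xi\in D$ is then determined by its restriction to $\mathrm{Gal}(L_2/L)=M$. This is a $G_F$-equivariant additive map $\Phi:M\to M$. Let $X\in\mathcal N$ commute with $Y$, and take $\tilde Y$ from Lemma 4. Fullness implies that $\rho_m(G_L)$ is the whole kernel of $\mathrm{SL}_n(W_m)\to\mathrm{SL}_n(k)$, because matrices congruent to $1$ mod $p^2$ are $p$th powers in that kernel. So infinitely many split $v$ have $\rho_m(\mathrm{Frob}_v)=\exp(p\tilde Y)$. Lemma 4 makes the functional $\langle X,\Phi(Y)\rangle$ available.

Suppose $\xi$ is killed by all these functionals. Lemma 6 gives $\Phi(Y)=[Y,Z]+cY$, and equivariance gives $Z\in M^{G_F}=0$.

Choose $g\in G_{F_\infty}$ with $\bar\rho(g)=1+J$ of order $p$. Then $J^n=0$ and $2n-1\le p-1$, so $1+g+\dots+g^{p-1}=(g-1)^{p-1}$ kills $M$. This has two consequences. First, $\xi(g^p)=0$. Second, all lifts of $1+J$ to $\mathrm{SL}_n(W_2)$ have the same $p$th power. Computing with a unipotent lift, we find $\rho_2(g^p)=1+pY$ with
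$$Y=J+\tfrac{p-1}2J^2+\cdots\ne0.$$
Thus $cY=0$, so $c=0$ and $\xi=0$. ∎

*Adding two primes.* For $a$ in $L^\times$ or $L_w^\times$, let $\chi_a$ be its Kummer character, with values in $\mathbb F_p$. Let $\mathrm{rec}_w$ be the local reciprocity map, sending uniformizers to Frobenius elements. The Hilbert symbol $(a,b)_w=\chi_a(\mathrm{rec}_w\,b)$ is alternating since $p$ is odd.

LEMMA 8. *Let $\Sigma$ be a nonempty finite set of places of $K$ containing the infinite places and those above $p$. Let $L'\supset L$ be finite and Galois over $K$, and unramified outside $\Sigma$. Let $w_1,\dots,w_s$ be places of $L$ above distinct split places in $\Sigma$, and let $a_t\in L_{w_t}^\times$. Let $g\in\mathrm{Gal}(L'/L)$ have image $-\frac12\sum_t\mathrm{rec}_{w_t}(a_t)$ in the largest elementary abelian $p$-quotient.*

*Then there are $\alpha\in L^\times$ and places $\mathfrak q,\mathfrak q'$ of $L$ above two distinct split places outside $\Sigma$, both with Frobenius conjugate to $g$, such that:*

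1. *modulo $p$th powers, $\alpha$ equals $a_t$ at $w_t$ and $1$ at the other places above $\Sigma$;*
2. *outside $\Sigma$, the divisor of $\alpha$ is $\mathfrak q+\mathfrak q'$ modulo $p$;*
3. *$\alpha$ is a $p$th power at $\sigma\mathfrak q$ and $\sigma\mathfrak q'$ for all $\sigma\ne1$ in $\mathrm{Gal}(L/K)$.*

*Proof.* We work modulo $p$th powers. We construct pairs $(\alpha_j,\mathfrak q_j)$ for $j\ge 1$. The $\mathfrak q_j$ will lie above distinct split places outside $\Sigma$ and have Frobenius conjugate to $g$. The $\alpha_j$ will satisfy:

* $\alpha_j$ equals $a_t^{1/2}$ at $w_t$, and $1$ at the other places above $\Sigma$;
* $\alpha_j$ equals $\alpha_i^{-1}$ at $\sigma\mathfrak q_i$, for $i<j$ and $\sigma\ne1$;
* the divisor of $\alpha_j$ outside $\Sigma$ is $\mathfrak q_j$.

Let $\Sigma'$ be the set of places occurring in the first two conditions. Let $y$ be the idele with the prescribed components on $\Sigma'$ and $1$ elsewhere. Let $H/L$ be the maximal elementary abelian $p$-extension unramified outside $\Sigma'$, a finite extension. By class field theory $\alpha_j$ exists provided $\mathfrak q_j$ has Frobenius $-\mathrm{rec}(y)$ in $H/L$.

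The components of $y$ at the $\sigma\mathfrak q_i$ are units, and $L'$ is unramified there. So $-\mathrm{rec}(y)$ agrees with $g$ on $H\cap L'$. Chebotarev's theorem now provides $\mathfrak q_j$ of degree one over $K$.

For $\sigma\neq 1$ put $s_j(\sigma)=(\sigma\alpha_j,\alpha_j)_{\mathfrak q_j}$. There are only finitely many such functions of $\sigma$, so $s_i=s_j$ for some $i<j$. Take $\alpha=\alpha_i\alpha_j$, $\mathfrak q=\mathfrak q_i$ and $\mathfrak q'=\mathfrak q_j$. Only condition 3 for $\mathfrak q'$ remains to be checked.

Let $\sigma\ne1$. At each place above $\Sigma$, either $\sigma\alpha_i$ is a $p$th power or both $\alpha_i$ and $\alpha_j$ are. Two applications of Hilbert reciprocity therefore give
$$(\sigma\alpha_i,\alpha_j)_{\mathfrak q_j}=-(\sigma\alpha_i,\alpha_j)_{\sigma\mathfrak q_i}=(\sigma\alpha_i,\alpha_i)_{\sigma\mathfrak q_i}=-s_i(\sigma).$$
Hence $(\sigma\alpha,\alpha_j)_{\mathfrak q_j}=s_j(\sigma)-s_i(\sigma)=0$. So the unit $\sigma\alpha$ is a $p$th power at $\mathfrak q_j$, and $\alpha$ is a $p$th power at $\sigma^{-1}\mathfrak q_j$. ∎

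*Moving the ramification.* Fix $S$ as in Proposition 2. Let $r$ be a lift of $\rho_m$ to $W_{m+1}$, let $X\in\mathcal N$, and let $a_t\in L_{w_t}^\times$, where the $w_t$ lie above distinct split places outside $S$.

Apply Lemma 8 with $L'=LK(r)$ and a suitable $g$. Take $\Sigma$ to consist of $S$, the places where $r$ ramifies, and those below the $w_t$. Let $h$ be the corestriction from $L$ to $K$ of $\chi_\alpha X$. We call the replacement of $r$ by $(1+p^mh)r$ a *move*.

The restriction of $h$ to $G_v$ is the sum of the local corestrictions over the places above $v$. So a move multiplies $r$ by $1+p^m\chi_{a_t}X$ at $w_t$, and by $1+p^m\chi_\alpha X$ at the two new places $\mathfrak q,\mathfrak q'$. At the other places of $\Sigma$ it changes $r$ only by conjugation, and it creates no further ramification. In particular it preserves properties 1 and 3 of Proposition 2, and hence fullness.

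Suppose $r$ ramifies at a split place $v\notin S$. Choose $w\mid v$ and a uniformizer $\pi$ of $L_w$. On inertia at $w$ we have $r=1+p^m\chi_\pi(X_1+\dots+X_l)$ with $X_i\in\mathcal N$. The moves with $X=X_i$ and $a=\pi^{-1}$, for $i=1,\dots,l$, make $r$ unramified at $v$. We call this *clearing* $v$.

PROPOSITION 3. *There is a full lift of $\rho_m$ to $W_{m+1}$ that is good everywhere.*

*Proof.* Start with the $r$ of Proposition 2.

First suppose $m\ge2$. By fullness $r(G_L)$ is the whole kernel of reduction mod $p$ in $\mathrm{GL}_n(W_{m+1})$, or in $\mathrm{SL}_n(W_{m+1})$ in Case 2. Its largest elementary abelian quotient is $\mathrm{Gal}(L_2/L)$. The places outside $S$ where $r$ ramifies split completely in $L_2$, so we may clear them using $g=1$ in every move. At each new place the resulting lift is $1+p^m\chi_\alpha X$ with $X\in\mathcal N$. It is good there by Lemma 4, with $\tilde Y=0$.

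Now suppose $m=1$. Write $r=1+px$ on $G_L$, so that $x:G_L\to M$ is a surjective, $G_K$-equivariant homomorphism. A *marking* of a split place $v\notin S$ is a choice of $w\mid v$ and of a uniformizer $\pi$ modulo $p$th powers. At $w$ the map $x$ is $\chi_\pi X$ plus an unramified homomorphism, for a unique $X$. Put $Y=x(\mathrm{rec}_w\pi)$, and call $(X,Y)$ the *type* of the marked place. By Lemma 4, $r$ is good at $v$ if $X\in\mathcal N$ commutes with $Y$.

In a move the element $g$ is now forced. Each of the two new places, marked by $\alpha$, has type
$$\Big(X,\ -\tfrac12\sum\nolimits_t x(\mathrm{rec}_{w_t}a_t)\Big).\tag{3}$$

Clear the ramified places outside $S$ once. After this, all ramified places outside $S$ are marked and have types $(X,Y)$ with $X\in\mathcal N$. Call a lift with such markings a *configuration*.

Let $\mathcal A=\bigoplus_{X\in\mathcal N}M$, and write $\{X,Y\}$ for the element $Y$ of the summand indexed by $X$. To a configuration attach the sum $\theta=\sum\{X,Y\}\in \mathcal A$ of its types. Let $\mathcal C\subset\mathcal A$ be generated by the $\{X,Y\}$ with $[X,Y]=0$.

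If $\theta=\sum_X\{X,Y_X\}$ lies in $\mathcal C$, we can finish as follows. For each $X$, make one move with $a_t=\pi_t^{-1}$ at all the marked places whose type begins with $X$. These become unramified. By (3) they are replaced by two places of type $(X,\frac12Y_X)$, where the lift is good.

Let $\mathcal R$ be the set of elements that can be added to $\theta$, starting from any configuration, by moves and changes of marking. It is closed under addition in the finite group $\mathcal A$, so it is a subgroup. It remains to show that $\mathcal R+\mathcal C=\mathcal A$.

We exhibit three kinds of elements of $\mathcal R$. Each time we begin with a marked split place outside $S$ at which $r$ is unramified. By fullness and Chebotarev's theorem we may prescribe the value of $x$ on its Frobenius.

(i) *If $X_i\in\mathcal N$ and $\sum X_i=0$, then $\sum\{X_i,Y\}\in\mathcal R$.* Take Frobenius value $-Y$, and make the moves with $X=X_i$ and $a=\pi$. The place ends unramified. By (3) the new places contribute $\sum\{X_i,Y\}$.

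(ii) *If $X,Y\in\mathcal N$, then $\{X,Y\}+\{Y,X\}\in\mathcal R$.* Take Frobenius value $0$ and a unit $u$ with $(u,\pi)_w=1$. Make the move with $X$ and $a=\pi$, whose new places contribute $0$. Now $x(\mathrm{rec}_wu)=(\pi,u)_wX=-X$. Make the move with $Y$ and $a=u$, whose new places contribute $\{Y,X\}$. The original place now has type $(X,Y)$.

(iii) *If $\sigma\in G_K$ and $\omega$ is the mod $p$ cyclotomic character, then $\{\omega(\sigma)^{-1}\sigma X,\sigma Y\}-\{X,Y\}\in\mathcal R$.* Take Frobenius value $Y$, and make the move with $X$ and $a=\pi$. The place acquires type $(X,Y)$, and the new places contribute $-\{X,Y\}$. Now change its marking to $(\sigma w,\sigma\pi)$. Since $\chi_{\sigma\pi}(\sigma g\sigma^{-1})=\omega(\sigma)\chi_\pi(g)$, its type becomes $(\omega(\sigma)^{-1}\sigma X,\sigma Y)$.

Consider a homomorphism $\mathcal A\to\mathbb F_p$ killing $\mathcal R+\mathcal C$, and write $b(X,Y)$ for its value on $\{X,Y\}$. By (i), $b$ extends to a biadditive form on $M$. By (ii) it is alternating. It kills $\mathcal C$, so Lemma 6 gives $b(X,Y)=\langle Z,[X,Y]\rangle$.

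By (iii), $b(\sigma X,\sigma Y)=\omega(\sigma)b(X,Y)$. Thus $\sigma^{-1}Z-\omega(\sigma)Z$ is orthogonal to $[M,M]=\mathfrak{sl}_n(k)$, and is a scalar. The commutative algebra $k[Z]$ is therefore $G_K$-stable. As $V$ is primitive, $Z$ is a scalar and $b=0$. Hence $\mathcal R+\mathcal C=\mathcal A$. ∎

*Proof of Theorems 1 and 2.* By Lemma 1 we may assume that $\bar\rho$ is primitive. By Proposition 1, $\rho_1=\bar\rho$ is good everywhere. Proposition 3 gives successive lifts $\rho_2,\rho_3,\dots$. In Case 1 we stop at $\rho_N$, which proves Theorem 1. In Case 2 the sequence is infinite, and its limit is a continuous lift to $W$. This proves Theorem 2. ∎

*Remark.* The proof of Theorem 1 does not pass to the limit. In a lift to $W$, inertia must act unipotently at any place $v\nmid p$ where $\bar\rho$ is unramified. The places supplied by Carayol's theorem have inertia $1+p^mcP$ with $P$ invertible, so they can serve only up to a level $p^N$ fixed in advance. This is why Case 2 uses Theorem C in their place.
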